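\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}[cor]{Lemma}
\newtheorem{prop}[cor]{Proposition}
\numberwithin{cor}{section}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ep}{\varepsilon}
\newcommand{\Sy}{\mathcal S}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\lmin}{\lambda_{\min}}
\newcommand{\lmax}{\lambda_{\max}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\intr}{int}

\begin{document}

\title[Sharpness of partial regularity]{Sharpness of partial regularity for fully nonlinear elliptic equations, and a singular solution in dimension four}
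\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in every dimension $n\ge6$ the singular set of a solution of a smooth, uniformly elliptic equation $F(D^2u)=0$ can have Hausdorff dimension arbitrarily close to $n$. The best codimension in the partial regularity theorem of Armstrong, Silvestre and Smart therefore tends to zero as the ellipticity ratio grows, and it lies between two negative powers of that ratio. The same solutions do not belong to $W^{2,1}$. By a related construction we obtain a solution in dimension four which is not $C^{1,1}$.
\end{abstract}

\maketitle

\section{Introduction}\label{I}

This paper concerns the size of the singular set of a viscosity solution of
\begin{equation}\label{eq}
F(D^2u)=0
\end{equation}
in a domain of $\R^n$, where $F$ is uniformly elliptic with constants $0<\lambda\le\Lambda$. A point is called singular if $u$ is not $C^2$ in any neighborhood of it.

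There are no singular points if $n=2$, by Nirenberg \cite{N}, or if $F$ is convex or concave, by Evans \cite{E} and Krylov \cite{K}. Nadirashvili and Vl\u{a}du\c{t} \cite{NV1} found the first nonclassical solution, and homogeneous examples are now known for all $n\ge5$ \cite{NTV,NV2}. Dimensions three and four have remained open; see \cite{C1,C2}.

Armstrong, Silvestre and Smart \cite{ASS} proved that if $F$ is $C^1$ and $DF$ is uniformly continuous, then $u$ is $C^{2,\alpha}$ off a closed set of Hausdorff dimension at most $n-\ep$. Their $\ep=\ep(n,\lambda,\Lambda)>0$ is the exponent in the $W^{2,\ep}$ estimate for supersolutions, which goes back to Lin \cite{Lin}. Le \cite{Le} showed that this exponent is at least $c_n(\lambda/\Lambda)^{C_n}$, and sharper bounds are due to Mooney \cite{M} and to Nascimento and Teixeira \cite{NT1,NT2}. For operators which are only Lipschitz, Chu \cite{C1} showed that the singular set can have positive measure when $n\ge5$, while the set where $u$ is not twice differentiable still has dimension at most $n-\ep$. In his five-dimensional examples the latter set is countable. Other results for nondifferentiable operators appear in \cite{GH,ST}.

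The exponent for supersolutions tends to zero as $\Lambda/\lambda\to\infty$ \cite[Remark 3.3]{ASS}. This limits the method of \cite{ASS}, but it says nothing about solutions of \eqref{eq}, and the homogeneous examples are singular only in codimension five or more. One could therefore hope to replace $n-\ep$ by $n-5$, by $n-1$, or at least by a bound below $n$ which is independent of the ellipticity. Our first result shows that none of this is possible. The hypotheses (F1) and (F2), stated in Section~\ref{P}, say that $F$ is uniformly elliptic and smooth with bounded derivatives.

\begin{thm}\label{large}
There are absolute constants $\gamma>0$ and $C_0$ with the following property. Let $n\ge6$ and $\Lambda/\lambda\ge C_0$, and put $\delta:=(\lambda/\Lambda)^\gamma$. Then there exist $F$ satisfying (F1) and (F2), a viscosity solution $u\in C(B_1)$ of \eqref{eq}, and a relatively closed set $\Sigma\subseteq B_1$, such that:
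\begin{enumerate}
\item[(i)] $u$ is smooth in $B_1\setminus\Sigma$ and is not twice differentiable at any point of $\Sigma$;
\item[(ii)] $\Sigma$ has Hausdorff dimension at least $n-\delta$;
\item[(iii)] $\int_{B_{1/2}\setminus\Sigma}|D^2u|^\delta\,dx=\infty$.
\end{enumerate}
\end{thm}

Let $\ep_*(n,\lambda,\Lambda)$ be the largest $\ep$ for which the theorem of \cite{ASS} is true. Combining Theorem~\ref{large} with the lower bound from \cite{ASS,Le}, we determine $\log(1/\ep_*)$ up to a dimensional factor.

\begin{cor}\label{rate}
If $n\ge6$ and $\Lambda/\lambda\ge C_0$, then $c_n(\lambda/\Lambda)^{C_n}\le\ep_*(n,\lambda,\Lambda)\le(\lambda/\Lambda)^\gamma$.
\end{cor}

By (i), the same upper bound applies to the codimension in Chu's theorem on twice differentiability. By (iii), solutions of \eqref{eq} need not belong to $W^{2,1}_{\rm loc}$, and their Hessians have no integrability exponent independent of the ellipticity.

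Our second result shows that the singular set can be nonempty in dimension four.

\begin{thm}\label{four}
Let $n=4$ and $\frac{11}{13}<\alpha\le1$. There exist $F$ satisfying (F1) and (F2), for some $\lambda$ and $\Lambda$, and a viscosity solution $u$ of \eqref{eq} in $B_1$, which is smooth in $B_1\setminus\{0\}$ and is not $C^{1,\alpha}$ in any neighborhood of the origin.
\end{thm}

The two proofs follow one plan. By a principle of Nadirashvili and Vl\u{a}du\c{t} \cite{NV1}, it is enough to find $u$ such that the differences $D^2u(x)-D^2u(y)$ are uniformly indefinite. We split the space into planes and start from a sum of harmonic cubics, one in each plane. Indefiniteness can be checked on a principal submatrix, so the function may vary rapidly in the remaining variables. Using this freedom, we add compactly supported perturbations which reproduce the original cubic on much smaller boxes with a much larger Hessian, and we iterate. Localized perturbations of a harmonic cubic were used by Chu \cite{C1} to insert copies of the solution of \cite{NTV}; no previously known singular solution enters here. The iteration is in the spirit of convex integration, and in particular of the amplification scheme of Le, Sun and Tran \cite{LST} for linear equations. In the linear problem each Hessian must be indefinite. Here we must compare all pairs of points, including points at different scales, and this is most of the work.

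We do not find the best power in Corollary~\ref{rate}. We also leave open whether Theorem~\ref{large} holds for $n=4,5$, and whether singular solutions exist for $n=3$.

Section~\ref{P} fixes the notation, and Section~\ref{OP} produces a smooth operator from a set of Hessians. Theorems~\ref{large} and~\ref{four} are proved in Sections~\ref{LS} and~\ref{D4}, which are independent of each other.

\section{Preliminaries}\label{P}

\subsection*{Notation and hypotheses}
We write $\Sy_n$ for the symmetric $n$-by-$n$ matrices, $|M|$ for the operator norm, and $\lmin(M)$, $\lmax(M)$ for the extreme eigenvalues. With the sign convention of \cite{ASS}, our hypotheses on $F:\Sy_n\to\R$ are:
\begin{enumerate}
\item[(F1)] $-\Lambda\tr N\le F(M+N)-F(M)\le-\lambda\tr N$ whenever $N\ge0$.
\item[(F2)] $F\in C^\infty(\Sy_n)$, and $D^jF$ is bounded for each $j\ge1$.
\end{enumerate}
They imply the hypotheses of \cite{ASS}.

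A matrix $M$ is \emph{indefinite} if $\lmin(M)<0<\lmax(M)$. It is \emph{$\kappa$-indefinite} if $\lmin(M)\le-\kappa|M|$ and $\lmax(M)\ge\kappa|M|$. If $y$ and $z$ are groups of variables, $M_{yz}$ is the corresponding block of $M$.

\subsection*{Elementary facts}
Indefiniteness is preserved by linear changes of variables, and a matrix with an indefinite principal submatrix is indefinite. A traceless matrix in $\Sy_n$ is $\frac1n$-indefinite. By the Cauchy--Schwarz inequality,
\begin{equation}\label{CS}
|N_{yz}|^2\le|\tr N_{yy}|\,|\tr N_{zz}|\qquad\text{if $N$ is semidefinite.}
\end{equation}
Both constructions are based on the harmonic cubic
\[
H(y):=\tfrac16(y_1^3-3y_1y_2^2),\qquad y\in\R^2 .
\]
The map $y\mapsto D^2H(y)$ is a linear bijection of $\R^2$ onto the traceless matrices in $\Sy_2$, and $D^2H(y)$ has eigenvalues $\pm|y|$.

\section{Construction of the operator}\label{OP}

The following is a version of the criterion of \cite{NV1} for sets invariant under a dilation. Our Hessians tend to infinity at the singular set, and this allows $F$ to be smooth everywhere.

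\begin{prop}\label{oper}
Let $\mu>1$ and $0<\kappa\le1$. Let $K$ be a nonempty, relatively closed subset of $\Sy_n\setminus\{0\}$ with $\mu K=K$. Assume that:
\begin{enumerate}
\item[(i)] $M-N$ is $\kappa$-indefinite for all $M,N\in K\cup\{0\}$;
\item[(ii)] each $M\in K$ has a neighborhood in $K$ which lies in a smooth embedded submanifold whose tangent vectors at $M$ are $\kappa$-indefinite.
\end{enumerate}
Then for each $R>0$ there is an $F$ satisfying (F1) and (F2), with $\Lambda/\lambda\le4n/\kappa$, which vanishes on $K\cap\{|M|\ge R\}$.
\end{prop}

\begin{proof}
On the space $\cT$ of traceless matrices, $\nu(A):=-\lmin(A)$ is sublinear and $|A|/n\le\nu(A)\le|A|$. If $A+tI$ is $\kappa$-indefinite, then $\nu(A)\ge t+\kappa|A+tI|\ge(1+\kappa)t$. Fix numbers
\[
\theta_0:=(1+\kappa)^{-1}<\theta_1<\theta_2<\theta_3:=\tfrac12(1+\theta_0).
\]
By (i), $K=\{A+g(A)I:A\in K'\}$ for a relatively closed set $K'\subseteq\cT\setminus\{0\}$, and, with $g(0):=0$,
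\begin{equation}\label{lip}
g(A)-g(B)\le\theta_0\nu(A-B)\qquad\text{for }A,B\in K'\cup\{0\}.
\end{equation}

The submanifold in (ii) is locally the graph of a smooth function over a submanifold of $\cT$, and the differential of this function at the given point is at most $\theta_0\nu$. By the Hahn--Banach theorem, the differential extends to $\cT$ with the same bound. Thus near each point of $K'$ the function $g$ has a smooth extension $g^i$ with $Dg^i\le\theta_1\nu$. Finitely many of these neighborhoods and their dilates by powers of $\mu$ cover $K'$. Patching with a dilation invariant partition of unity $\{\eta_i\}$, whose sum is $1$ near $K'$, we get a smooth function $g_1=\sum\eta_ig^i$ on $\cT\setminus\{0\}$ with $g_1(\mu A)=\mu g_1(A)$. On $K'$ we have $g_1=g$ and $\sum g^iD\eta_i=0$, so $Dg_1\le\theta_1\nu$ there.

We claim that, for small $\delta>0$,
\[
g_1(A)-g_1(B)\le\theta_2\nu(A-B)\quad\text{for }A,B\in V:=\{A\ne0:\dist(A,K')\le\delta|A|\}.
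\]
Otherwise take violating pairs as $\delta\to0$, dilated so that the larger norm lies in $[1,\mu]$. A subsequence converges to a pair in $K'\cup\{0\}$. Distinct limits contradict \eqref{lip}, and equal limits contradict $Dg_1\le\theta_1\nu$ on $K'$.

Hence the McShane extension $g_2(A):=\inf_{B\in V}\big(g_1(B)+\theta_2\nu(A-B)\big)$ equals $g_1$ on $V$ and satisfies the claimed inequality on all of $\cT$. Choose a cutoff $\zeta$, with bounded derivatives of every order, which equals $1$ on $K'\cap\{|A|\ge R/2\}$ and whose support has a neighborhood of fixed width inside $V\cap\{|A|\ge R/4\}$. On that neighborhood each derivative of $g_2$ of positive order is bounded, by scaling. Let $g_2^h$ be the mollification of $g_2$ at scale $h$, and set $g_3:=g_2^h+\zeta(g_2-g_2^h)$. The last term is $O(h)$ in $C^1$, so $Dg_3\le\theta_3\nu$ for small $h$. Each derivative of $g_3$ of positive order is bounded.

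Define $F(A+tI):=g_3(A)-t$. Then (F2) holds, and $F$ vanishes where required because $|g(A)|\le|A|$. If $N=B+tI\ge0$ with $B\in\cT$, then $\nu(B)\le t$ and $\nu(-B)\le(n-1)t$. Therefore $-nt\le F(M+N)-F(M)\le-(1-\theta_3)t$. This gives (F1) with $\Lambda=1$ and $\lambda=\kappa/(4n)$.
\end{proof}

\section{Singular sets of almost full dimension}\label{LS}

In this section $x=(a,b,c)\in\R^2\times\R^2\times\R^2$, and $s$ is a large parameter. The constants $C$ and those implied by $O(\cdot)$ are absolute. Set
\[
\sigma=s^{-4},\quad\eta=s^{-13},\quad\tau=s^4,\quad L=s^{180},\quad\rho=s^{-120},\quad k=s^{163},\quad r=\rho/k,\quad\mu=s^{26},
\]
so that
\begin{equation}\label{rel}
L^2\rho^3=1,\qquad L\eta=\tau k,\qquad L^3r^2=\mu^{-1},\qquad Lr=s^{-103}.
\end{equation}
For $0\le i\le40$ let $Q_i:=[-1+i/s,1-i/s]^2$. Choose $\chi_i\in C_c^\infty(\intr Q_i)$ such that $0\le\chi_i\le1$, $\chi_i=1$ on $Q_{i+1}$, $y_1\partial_1\chi_i(y)\le0$, and $|D^j\chi_i|\le Cs^j$ for $j\le3$. Put
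\[
P_i:=Q_{20+i}\times Q_{10+i},\qquad\zeta_i(a,b):=\chi_{20+i}(a)\chi_{10+i}(b),\qquad\cQ:=P_0\times Q_{30}.
\]
Let $h(y):=H(y_1+3,y_2)$, and note that $|D^2h|\ge2$ on $Q_0$. A \emph{model} is a polynomial which, up to an affine function, has the form
\[
U=Lh(a)+h(b)+L^2h(c)+\tau c_1\,a\cdot b+\sigma a_2b_1+a\cdot A_1b+b\cdot A_2c+c\cdot A_3a,
\]
where the $2$-by-$2$ matrices $A_i$ satisfy $|A_1|\le s^{-15}$, $|A_2|\le s^{83}$ and $|A_3|\le s^{185}$. The Hessian of a model takes values in the space $\cW\subseteq\Sy_6$ of matrices whose three diagonal blocks are traceless.

\subsection*{The basic step}
We perturb a model $U$ twice. The first perturbation does not depend on $U$:
\[
\phi:=\zeta_0(a,b)\sum_m\chi_0(\xi)\big(\eta a_2b_1+\eta a_1\,b\cdot\xi-\tau\rho\,\xi_1\,a\cdot b\big),\qquad\xi:=c/\rho-m,
\]
where $m$ ranges over $2\Z^2\cap\rho^{-1}Q_{32}$. The summands have disjoint supports in the interior of $P_0\times Q_{31}$. We call the boxes $\{(a,b)\in P_1,\ \xi\in Q_1\}$ the \emph{cores}. On a core, $D^2(U+\phi)$ has the same diagonal blocks as $D^2U$.

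For $M\in\Sy_6$ define
\[
\ell_0(M):=M_{a_2b_1},\qquad\ell(M):=(M_{a_1b_1}-M_{a_2b_2},\,M_{a_1b_2}).
\]
Both vanish when $M_{ab}$ is a multiple of the identity. If $(a,b)\in P_1$ and $\xi\in Q_0$, then $W=D^2(U+\phi)(x)$ satisfies
\begin{equation}\label{read}
\ell_0(W)=\sigma+\eta\chi_0(\xi)+O(s^{-15}),\qquad\ell(W)=\eta\chi_0(\xi)\xi+O(s^{-15}),
\end{equation}
where the errors are constants determined by $A_1$. On each core we use the coordinate
\[
y:=k\,\ell(W)/\eta=k\big(\xi+O(s^{-2})\big),
\]
which differs from $c/r$ by a constant. The second perturbation is $\psi:=L^{-1}\beta(a,b,y)$ on each core and $\psi:=0$ elsewhere, where
\[
\beta(a,b,y):=\zeta_3(a,b)\sum_p\Big((1-r/\mu)\chi_0(\omega)h(\omega)+\sigma\chi_1(\omega)b_2\omega_1\Big),\qquad\omega:=y-p,
\]
and $p$ ranges over $2\Z^2\cap kQ_5$. On the support of $\psi$ we have $(a,b)\in P_3$ and $\xi\in Q_4$, so $\psi$ is smooth. Let
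\[
v:=U+\phi+\psi .
\]

\begin{lem}\label{child}
For each pair $(m,p)$ there is $d\in\R^2$, with $|d|\le C/\mu$, such that on the set $\{(a,b)\in P_4,\ \omega\in Q_2\}$ the function $Lv$ is a model in the variables $x'=(a',b',c'):=(b,\omega+d,a)$.
\end{lem}

\begin{proof}
Write $c=c^0+r\omega$. On this set all the cutoffs equal $1$, and up to an affine function
\begin{multline*}
Lv=L^2h(a)+Lh(b)+\big[L^3h(c^0+r\omega)+(1-r/\mu)h(\omega)\big]+\tau a_1\,b\cdot\omega+\sigma b_2\omega_1\\
+Lr\,b\cdot A_2\omega+Lr\,\omega\cdot A_3a+a\cdot Ab,
\end{multline*}
where $A$ is a constant matrix with $|A|\le CL\tau$. We used that $\tau(c_1-\rho\xi_1)$ is constant and that $L\eta/k=\tau$. Since $L^3r^2=\mu^{-1}$, the Hessian in $\omega$ of the bracket is $D^2h(\omega+d)$, with $d=\mu^{-1}(c^0+(3-3r,0))$. So $Lv$ has the form of a model in $x'$, with matrices of norms at most $s^{-20}$, $s^{82}$ and $Cs^{184}$.
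\end{proof}

The box $\{x'\in\cQ\}$ is called a \emph{child}. It lies in $\{(a,b)\in P_{10},\ \omega\in Q_9\}$. The children are disjoint, and their number $J$ does not depend on $U$ and satisfies
\begin{equation}\label{count}
J\ge(1-C/s)\rho^{-2}k^2=(1-C/s)r^{-2}.
\end{equation}
The linear part of the map $x'\mapsto x$ is $T(a',b',c')=(c',a',rb')$. Passing to a child therefore transforms Hessians by
\[
\cR M:=L\,T^tMT .
\]
We have $T^3=rI$, and so $\cR^3M=M/\mu$.

\subsection*{Comparison of Hessians}
As $U$ ranges over all models, let $K_1$ be the set of matrices $D^2v(x)$ with $x\in\cQ$ not interior to a core. Let $K_2$ be the set of matrices $D^2v(x)$ with $x$ in a core but not interior to a child. These sets are compact, and their elements have norms between $1$ and $s^C$.

\begin{lem}\label{mfd}
There are smooth embedded submanifolds $\cM_1,\cM_2\subseteq\Sy_6$, in each of which all differences are $s^{-C}$-indefinite, with the following property. For every model $U$, we have $D^2(U+\phi)(x)\in\cM_1$ for all $x\in\R^6$, and $D^2v(x)\in\cM_2$ for all $x$ in a core. In particular, $K_i\subseteq\cM_i$.
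\end{lem}

\begin{proof}
We regard $a,b,c,y$ as affine functions of $W\in\cW$ through
\[
W_{aa}=LD^2h(a),\quad W_{bb}=D^2h(b),\quad W_{cc}=L^2D^2h(c),\quad y=k\ell(W)/\eta .
\]
With $S:=\diag(I,I,I/r)$, define
\[
\Phi_1(W):=W+D^2\phi(a,b,c),\qquad\Phi_2(W):=W+L^{-1}S\,D^2\beta(a,b,y)\,S .
\]
The sets $\cM_i:=\Phi_i(\cW)$ contain the stated Hessians. Let $\pi_1M:=\diag(M_{aa},M_{bb},\rho^2M_{cc})$, and let $\pi_2M$ be the principal submatrix of $M$ in the variables $(a,b)$.

Let $Z=W-\widetilde W$ and $N=\Phi_i(W)-\Phi_i(\widetilde W)$. By \eqref{rel}, the increment of $(a,b,c/\rho)$ is at most $C|\pi_1Z|$, and the third derivatives of $\phi$ in these variables are $O(\eta s^3)$. The increment of $(a,b,y)$ is at most $Ck\eta^{-1}|\pi_2Z|=CLs^{-4}|\pi_2Z|$, and $D^3\beta=O(s^3)$. So for $i=1,2$ and an absolute constant $C_1$,
\[
|\pi_iN-\pi_iZ|\le Cs^{-1}|\pi_iZ|,\qquad|N-Z|\le s^{C_1}|\pi_iZ| .
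\]
Both $Z$ and $\pi_iZ$ are traceless. We use the first inequality if $|\pi_iZ|\ge s^{-C_1-1}|Z|$, and the second otherwise. In either case $N$ has eigenvalues of both signs of size at least $s^{-C}|Z|$, while $|N|\le s^C|Z|$. This also shows that the smooth map $\Phi_i$ is bi-Lipschitz, and hence an embedding.
\end{proof}

We say that $M$ and $N$ are \emph{separated} if $M-N$ has eigenvalues of both signs of size at least $1/L$. Two sets are separated if each element of one is separated from each element of the other.

\begin{lem}\label{sep}
The following hold for large $s$.
\begin{enumerate}
\item[(a)] The sets $\{0\}$, $\cR K_1$ and $\cR^j(K_1\cup K_2)$, $j\ge2$, are separated from $K_1\cup K_2$.
\item[(b)] The set $\cR K_2$ is separated from $K_2$.
\item[(c)] Each $M\in K_2\cup\cR K_2$ belongs to $\cM_1$ or is separated from $K_1$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $N\in K_1\cup K_2$ be the Hessian at a point $(\tilde a,\tilde b,\tilde c)\in\cQ$, for some model. From the definitions and \eqref{read},
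\begin{gather}
N_{aa}=LD^2h(\tilde a)+O(s^{-11}),\quad N_{bb}=D^2h(\tilde b)+O(s^{-11}),\quad\ell_0(N)=\sigma+O(s^{-11}),\label{all}\\
N_{cc}=L^2\big(D^2h(\tilde c)+O(s^{-11})\big)\quad\text{if }N\in K_1,\label{one}\\
|\tr N_{aa}|+|\tr N_{bb}|\le Cs^2/L,\quad\ell_0(N)=\sigma+\eta+O(s^{-15})\quad\text{if }N\in K_2.\label{two}
\end{gather}

\emph{Step 1: proof of (a).} By \eqref{all}, every $M$ with $|M_{bb}|\le1$ is separated from $K_1\cup K_2$. The block $(\cR N)_{bb}=Lr^2N_{cc}$ is $O(1/\mu)$ for $N\in K_1$ and $O(s^2)$ for $N\in K_2$. The block $(\cR^2N)_{bb}=L^2r^2N_{aa}$ is $O(1/\mu)$. Since $\cR^3=\mu^{-1}$, this proves (a).

\emph{Step 2: proof of (c) for $M=D^2v(x)\in K_2$.} If $x$ is not in the support of $\psi$, then $M\in\cM_1$. So assume that $(a,b)\in P_3$ and $\xi\in Q_4$, and let $N\in K_1$. If $(\tilde a,\tilde b)\notin P_2$, then by \eqref{all} the $aa$ or the $bb$ block separates $M$ from $N$. Otherwise $N_{aa}$ and $N_{bb}$ are traceless, and \eqref{read} gives
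\[
(\ell_0,\ell)(M-N)=\eta\,(1-t,\ \xi-t\tilde\xi)+O(s^{-15}),
\]
where $0\le t\le1$, and either $t=0$ or $\tilde\xi\in Q_0\setminus\intr Q_1$. Since $\xi\in Q_4$, we have $|1-t|+|\xi-t\tilde\xi|\ge1/s$. Thus $\pi_2(M-N)$ has norm at least $s^{-14}/C$ and trace $O(s^2/L)$, and $M$, $N$ are separated.

\emph{Step 3: proof of (b).} Let $M=\cR D^2v(x)\in\cR K_2$. If $y\notin p+Q_0$ for every $p$, then $M_{bb}=O(1/\mu)$, and $M$ is separated from $K_1\cup K_2$. So assume that $\omega=y-p\in Q_0$. We have
\begin{equation}\label{RM}
M_{aa}=LD^2h(b)+O(s^2),\qquad M_{bb}=O(s^2),\qquad M_{cc}=L^2D^2h(a)+O(s^2).
\end{equation}
If $b\notin Q_{19}$, the $aa$ block separates $M$ from $K_1\cup K_2$, because $\tilde a\in Q_{20}$. So assume that $b\in Q_{19}$. There $\beta$ is affine in $b$, and hence
\begin{equation}\label{flag}
\tr M_{aa}=0,\qquad\ell_0(M)=\sigma\chi_{23}(a)\,\partial_1\big(\omega_1\chi_1(\omega)\big)+O(s^{-20})\le\sigma+Cs^{-20}.
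\end{equation}
If $N\in K_2$ were not separated from $M$, then $\pm(N-M)+L^{-1}I\ge0$ for one choice of sign. By \eqref{two} and \eqref{flag}, $\ell_0(N-M)\ge\eta/2$. Applying \eqref{CS} to the groups $a$ and $b$, we would get $\eta^2/4\le Cs^4/L$, which is false.

\emph{Step 4: proof of (c) for $M\in\cR K_2$.} By Step 3 we may assume that $\omega\in Q_0$ and $b\in Q_{19}$. Let $N\in K_1$. If $a\notin Q_{29}$, the $cc$ block separates $M$ from $N$, by \eqref{one} and \eqref{RM}. Assume that $a\in Q_{29}$.

If $\omega\notin Q_1$, then $\ell_0(N-M)\ge\sigma/2$. As in Step 3, a failure of separation would give $\sigma^2/4\le Cs^{-11}s^2$, which is false. If $\omega\in Q_1\setminus Q_2$, then $M_{bb}=D^2h(\omega)+O(s^{-2})$, and the $bb$ block separates because $\tilde b\in Q_{10}$. Finally, if $\omega\in Q_2$, Lemma~\ref{child} gives $M=D^2U'(x')$ for a model $U'$ and a point $x'\notin\intr\cQ$. Since $\phi$ vanishes near $x'$, we have $M\in\cM_1$.
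\end{proof}

\begin{lem}\label{hyp6}
The set $K:=\bigcup_{j\in\Z}\cR^j(K_1\cup K_2)$ satisfies the hypotheses of Proposition~\ref{oper} with $\kappa=s^{-C}$.
\end{lem}

\begin{proof}
We have $\mu K=K$, and the compact sets $\cR^jK_i$ form a locally finite family in $\Sy_6\setminus\{0\}$. Since $\cR^3$ is a dilation, any power of $\cR$ changes the constant of indefiniteness by at most a factor $s^C$. For (i), it therefore suffices to take $N\in K_1\cup K_2$, and $M=0$ or $M\in\cR^j(K_1\cup K_2)$ with $j\ge0$. By Lemma~\ref{sep}, these matrices are separated or lie in the same $\cM_i$. Their norms are at most $s^C$, so (i) follows from Lemma~\ref{mfd}.

By parts (a) and (c) of Lemma~\ref{sep}, a neighborhood of $K_1$ in $K$ lies in $\cM_1$. By (a) and (b), the sets $\cR^jK_2$ are pairwise disjoint. So a point of $K_2$ which is in none of the sets $\cR^jK_1$ has a neighborhood in $K$ contained in $K_2\subseteq\cM_2$. Applying powers of $\cR$, we obtain (ii).
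\end{proof}

\begin{proof}[Proof of Theorem~\ref{large}]
Suppose first that $n=6$. Start with a model on $\cQ$, the cell of generation $0$, and perform the basic step. By Lemma~\ref{child} we can repeat the step in each child, and so on. There are $J^j$ disjoint cells of generation $j$, and the perturbations made in them are $O(L^{-j})$. The process thus converges uniformly to a function $u\in C(\cQ)$. In the coordinates of a cell of generation $j$, the function $L^ju$ differs from a model by $O(1)$.

Let $\Sigma$ be the compact set of points which lie in a cell of every generation. In $\intr\cQ\setminus\Sigma$ the function $u$ is smooth, and $D^2u\in\bigcup_{j\ge0}\cR^{-j}(K_1\cup K_2)$. This subset of $K$ stays away from $0$. By Lemma~\ref{hyp6} and Proposition~\ref{oper}, $u$ is a classical solution of \eqref{eq} off $\Sigma$, for an $F$ satisfying (F1) and (F2) with ellipticity ratio at most $s^{C_2}$. Here $C_2$ is absolute.

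The cells of generation $3i$ are translates of $r^i\cQ$. Let $x_0\in\Sigma$. In the coordinates of its cell of generation $3i$, it has $a\in Q_{30}$. For a unit vector $e\in\R^2$, the centered second difference quotient of $u$ at $x_0$ with increment $r^is^{-1}(e,0,0)$ is therefore
\[
\mu^i\big(L\,e\cdot D^2h(a)e+O(s^2)\big).
\]
Choosing eigenvectors $e$, we see that these quotients are unbounded above and below as $i\to\infty$. No $C^2$ function can touch $u$ at $x_0$ from either side. Hence $u$ is a viscosity solution in $\intr\cQ$, and (i) holds.

Consider the probability measure on $\Sigma$ which gives mass $J^{-j}$ to each cell of generation $j$. A ball of radius between $r^{i+1}$ and $r^i$ meets at most $C$ cells of generation $3i$, so it has mass at most $CJ^{-3i}$. By the mass distribution principle and \eqref{count}, the Hausdorff dimension of $\Sigma$ is at least
\[
\frac{3\log J}{\log(1/r)}\ge6-\frac{C}{s\log s}\ge6-\frac1s .
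\]
In a cell of generation $3i$, the part where $c\notin Q_{31}$ has relative volume at least $1/s$ and meets no later cell. On it $|D^2u|\ge\mu^i$. Therefore
\[
\int_{\cQ\setminus\Sigma}|D^2u|^{1/s}\,dx\ge\frac{|\cQ|}{s}\sum_{i\ge0}\big(J^3r^6\mu^{1/s}\big)^i=\infty,
\]
because $J^3r^6\ge1-C/s$ and $\mu^{1/s}\ge1+26s^{-1}\log s$.

The last two conclusions hold in every cell, and hence in every ball centered on $\Sigma$. We rescale a small such ball to $B_1$. Taking $\gamma:=1/C_2$ and $s:=(\Lambda/\lambda)^\gamma$, and multiplying $F$ by a constant, we obtain the theorem for $n=6$. For $n>6$ we add dummy variables and use the operator $F(M')-\lambda\tr M''$, where $M'$ and $M''$ are the diagonal blocks of sizes $6$ and $n-6$.
\end{proof}

\section{A singular solution in dimension four}\label{D4}

We discard the notation of Section~\ref{LS} and write $x=(z,w)\in\R^2\times\R^2$. With only two planes, we need one more way to recognize an indefinite difference. We will arrange, roughly speaking, that $\Delta_zu$ increases and $\Delta_wu$ decreases toward the origin. Let
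\[
U:=H(z)+H(w),\qquad Q:=\{|z|,|w|\le64\},\qquad Q^*:=\{|z|,|w|\le200\}.
\]

\subsection*{The basic step}
Fix a smooth even function $\chi:\R\to[0,1]$ which equals $1$ on $[-1,1]$ and is positive exactly on $(-2,2)$. For $y\in\R^2$ write $\chi(y):=\chi(|y|)$ and $H^*(y):=H(y_2,y_1)$. Let $A$ be a large absolute constant. We need the following fixed functions.

First, let
\[
G(w):=\big(Aw_1\chi(w/16),0\big)+\chi(w/32)\big(\tfrac12w_2^2,\,w_1w_2\big),\qquad q(t):=\big(-\tfrac12t^2\chi(t/16),\ t\chi(t/8)\big).
\]
We have $\partial_1G_1=A$ for $|w|\le16$, $DG_2=(w_2,w_1)$ for $|w|\le32$, and $\partial_1G_1\le A-1$ for $|w|\ge32$. Likewise $q_1'=-t$ for $|t|\le16$, and $q_2'=0$ for $|t|\ge16$. Hence
\begin{gather}
|DG(\tilde w)|\ge1\quad\text{and}\quad|DG(w)-DG(\tilde w)|\ge1\qquad\text{if }|\tilde w|\le9,\ |w|\ge16,\label{G}\\
|q'(t)-q'(\tilde t)|\ge1\qquad\text{if }|\tilde t|\le2,\ |t|\ge4.\label{q}
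\end{gather}

Second, define $p$ by $p(0)=p'(0)=0$ and $p''(t)=\frac12\chi(t/4)+\frac12\chi(t/32)$. Then $p'$ is bounded, and $p''\ge\frac12$ on the support of $q$.

Third, let $\psi$ be a smooth function supported in $\{|\omega|\le2\}\subseteq\R^2$ such that
\[
\psi=\text{const}-\tfrac A2|\omega|^2-H^*(\omega)\ \text{ for }|\omega|\le\tfrac14,\qquad\Delta\psi>-2A\ \text{ for }|\omega|>\tfrac14,
\]
and such that $D^2(\psi+H^*)$ is $\frac1{100}$-Lipschitz on $\{|\omega|\le\frac12\}$. To obtain it, take $\psi=\psi_0-\chi H^*$, where $\psi_0$ is radial and compactly supported and $\Delta\psi_0$ is prescribed as follows. It equals $-2A$ for $|\omega|\le\frac14$ and is larger elsewhere. It is $C^2$-close to $-2A$ for $|\omega|\le\frac12$, is nonnegative for $|\omega|\ge1$, vanishes for $|\omega|\ge2$, and has integral zero. This works if $2A>\sup|\Delta(\chi H^*)|$.

Fourth, let $P$ be a smooth radial function on $\R^2$ with $\Delta P>0$, such that $D^2P=c_0I$ on the unit disk and $P(\zeta)=\log(1+|\zeta|^2)$ for $|\zeta|\ge2$.

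We choose positive constants $\ep_1,\dots,\ep_5$ in this order, each sufficiently small in terms of the preceding ones, and then a large number $k$. The constants $C,c>0$ are absolute. The symbols $O(\cdot)$ and $o(\cdot)$ refer to $k\to\infty$ with the $\ep_i$ fixed. Put
\[
\beta:=\ep_2\ep_3/k,\qquad\sigma:=(\ep_1/\beta)^{1/2},\qquad R:=(\ep_4\beta)^{-1/3},\qquad\delta:=(\log k)^{-2}.
\]
We use the rescaled variables $\omega:=(kw_1,\sigma w_2)$ and $\zeta:=Rz$, and the harmonic map $f(\omega):=\big(\frac12(\omega_2^2-\omega_1^2),\ \frac\sigma k\omega_1\omega_2\big)$. Define
\begin{align*}
\phi_1&:=\ep_1\chi(z/16)\,z\cdot G(w),\\
\phi_2&:=\ep_2k^{-1}\chi(z/4)\chi(w_2/4)\big[-\chi(w_1)p(\omega_1)+\ep_3\,z\cdot q(\omega_1)\big],\\
\phi_3&:=\chi(z)\big[\ep_4\beta\psi(\omega)-\chi(\omega)H(w)\big],\\
\phi_4&:=\beta\chi(8\omega)\big[\ep_4\delta\chi(z/\ep_5)\big(P(\zeta)-2\log R\big)-\chi(2\zeta)\,z\cdot f(\omega)\big].
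\end{align*}
Let $u_i:=U+\phi_1+\dots+\phi_i$ and $v:=u_4$. Then $v=U$ outside $Q$. Put $E_1=S_1:=\R^4$ and
\begin{align*}
E_2&:=\{|z|,|w|\le16\},&S_2&:=\{|z|,|w_2|\le8,\ |w_1|\le2\},\\
E_3&:=\{|z|,|w_2|,|\omega_1|\le4\},&S_3&:=\{|z|,|\omega|\le2\},\\
E_4&:=\{|z|\le1,\ |\omega|\le\tfrac12\},&S_4&:=\{|z|\le2\ep_5,\ |\omega|\le\tfrac14\}.
\end{align*}
These sets are convex, $E_i\supseteq S_i\supseteq E_{i+1}$, and $\phi_i$ is supported in $S_i$. Let $\Omega:=\{|z|\le\ep_5,\ |\omega|<\frac14\}$. Up to terms bilinear in $z$ and $w$, we have
\begin{align}
u_2&=H(z)+H(w)+\beta z\cdot f(\omega)-\frac{\beta\omega_1^2}{2\ep_3}&&\text{on }E_3,\label{u2}\\
(\ep_4\beta)^{-1}u_3&=H(\zeta)+\psi(\omega)+\frac{\zeta\cdot f(\omega)}{\ep_4R}-\frac{\omega_1^2}{2\ep_3\ep_4}&&\text{on }E_4.\label{u3}
\end{align}

\begin{lem}\label{est}
The function $v$ has the following properties.
\begin{enumerate}
\item[(a)] The derivatives of $\phi_3$ in $(z,\omega)$ of order at most three are bounded by $C\ep_4\beta$. Those of $\phi_4$ in $(\zeta,\omega)$ are $o(\beta)$. Outside $\Omega$, those of $\phi_4$ in $(z,\omega)$ are also $o(\beta)$.
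\item[(b)] $|D_z^2v-D^2H(z)|\le C\ep_1$ everywhere, $\Delta_zv>0$ on $\Omega$, and $\lmin(D_z^2v)\le0$ outside $S_4$.
\item[(c)] On $S_2\setminus\Omega$ we have $|D^2_{zw}v-\ep_1DG(w)|\le C\ep_2$ and $|\Delta_zv|\,(1+|D_w^2v|)\le C\ep_2$.
\item[(d)] On $Q$ we have $|D_z^2v|<100$ and $\lmax(D_w^2v)<100$. On $Q\setminus S_2$ we have $|D_w^2v|<100$.
\item[(e)] Let $\Theta:=(\ep_4\beta)^{-1}(\Delta_\omega v-\Delta_\omega v(0))$. Then $\Theta=o(1)$ on $S_4$, and $\Theta\ge c$ at the points of $Q^*$ where $|z|>2$ or $|\omega|>\frac12$. Moreover, $\Theta\ge0$ on $Q^*\setminus\big(S_4\cap\{|\omega|>\frac18\}\big)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) As a polynomial in $\omega$, $H(w)$ has coefficients $O(k^{-2})=o(\beta)$. This gives the bound for $\phi_3$. For $\phi_4$, note that $\delta\log R\to0$ and that the derivatives of $P$ are bounded. Where $|z|\ge\ep_5$, we have $\chi(2\zeta)=0$ and $P(\zeta)-2\log R=\log(R^{-2}+|z|^2)$.

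(b) The first bound follows from the definitions and (a), since $\beta R^2\to0$. For $|z|\le1$ the functions $\phi_1,\phi_2,\phi_3$ are affine in $z$, so $\Delta_zv=\Delta_z\phi_4$. On $\Omega$ this is positive, because $\Delta P>0$ and the term containing $f$ is $O(\beta/R)=o(\beta\delta)$ in $C^2$ as a function of $\zeta$ and is supported in $\{|\zeta|\le1\}$. Outside $S_4$, either $\Delta_zv=0$, or $|z|>1$ and the first bound applies.

(c) On $S_2$ we have $\phi_1=\ep_1z\cdot G(w)$. The first bound follows from (a) and the boundedness of $p'$ and $q'$. Where $|\omega_1|\le64$, we have $|\Delta_zv|\le C\ep_2/k$ and $|D_w^2v|\le Ck$. Elsewhere $|\Delta_zv|\le C\ep_2$ and $|D_w^2v|\le C$.

(d) Only the bound on $\lmax(D_w^2v)$ in $S_2$ needs proof. Write $\vartheta:=\chi(z/4)\chi(w_2/4)$. Up to an error of norm at most $C\ep_2$, the matrix $D_w^2\phi_2$ equals $\ep_2k\vartheta(-p''+\ep_3z\cdot q'')\,e_1\otimes e_1$, which is nonpositive. This suffices outside $S_3$. On $S_3$, \eqref{u2} and (a) give
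\[
D_\omega^2(v-U)\le\beta\big(CI-\ep_3^{-1}e_1\otimes e_1\big)\le C\beta\,e_2\otimes e_2,
\]
and hence $D_w^2(v-U)\le C\ep_1I$.

(e) We have $\Delta_\omega v(0)=-\beta/\ep_3-2A\ep_4\beta$. On $Q^*$,
\[
\beta^{-1}\Delta_\omega u_2=-\ep_3^{-1}\vartheta\,p''(\omega_1)+\mathcal E,\qquad|\mathcal E|\le C/\ep_1 .
\]
If $\vartheta p''>\frac12$, then the point lies in $S_2$ and $|\omega_1|\le8$, and there $\mathcal E=(1-\vartheta)z_1+o(1)$. Whether or not $\vartheta p''>\frac12$, it follows that $\beta^{-1}\Delta_\omega u_2\ge-\ep_3^{-1}-o(1)$. Thus $\Theta\ge2A-o(1)$ on $Q^*\setminus S_3$. On $S_3$, by \eqref{u2},
\[
\Theta=2A+\chi(z)\Delta\psi(\omega)+(\ep_4\beta)^{-1}\Delta_\omega\big[(1-\chi(z)\chi(\omega))H(w)+\phi_4\big].
\]
The last term is $o(1)$, which gives the first two assertions. If $|\omega|\le\frac12$ and the point is not in $S_4\cap\{|\omega|>\frac18\}$, then $\Delta_\omega\phi_4=0$, and so $\Theta\ge(1-\chi(z))(2A-o(1))\ge0$.
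\end{proof}

\subsection*{Comparison of Hessians}
We first compare two points within one step.

\begin{lem}\label{within}
If $X,Y\in Q^*$ are distinct, then $D^2v(Y)-D^2v(X)$ is indefinite. So is $\partial_eD^2v(Y)$ for every unit vector $e$.
\end{lem}

\begin{proof}
Let $i$ be the largest index for which one of the points, say $Y$, lies in $S_i$. Then $v=u_i$ near both points. Put $N:=D^2v(Y)-D^2v(X)$.

\emph{Step 1.} We show that every average of $\partial_eD^2u_i$ over points of $E_i$ is indefinite. This proves the second assertion, and also the first when $X\in E_i$.

For $i=1$, the matrix $\partial_eD^2U$ has eigenvalues of both signs of size at least $\frac12$, and $|D^3\phi_1|\le C\ep_1$. For $i=4$ we argue in the same way in the variables $(\zeta,\omega)$. By \eqref{u3} and Lemma~\ref{est}(a), the third derivatives of $(\ep_4\beta)^{-1}v$ are close to those of $H(\zeta)-H^*(\omega)$.

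For $i=2$, write $e=(e',e'')$ and consider the principal submatrix of $\partial_eD^2u_1$ in the variables $(z,w_2)$. It is constant on $E_2$. Its $zz$ block is $D^2H(e')$, and its $zw_2$ block is $\ep_1(e_2'',e_1'')$. It is indefinite if $e'\ne0$, and also if $e'=0$, by \eqref{CS}. The contribution of $\phi_2$ to this submatrix involves at most one derivative in $w_1$, so it is bounded by $C\ep_2$. We conclude by compactness of the unit sphere.

For $i=3$ we use the variables $(z,\omega)$. By \eqref{u2} and Lemma~\ref{est}(a), the third derivatives of $\beta^{-1}u_3$ are within $C\ep_4$ of those of $V:=\beta^{-1}H(z)+\frac12z_1(\omega_2^2-\omega_1^2)$. The matrix $\partial_eD^2V$ has eigenvalues of both signs of size at least $\frac1{10}$. Indeed, if $|e'|\ge\beta/10$, the $zz$ block shows this. Otherwise the diagonal blocks have norm at most $\frac1{10}$, while the off-diagonal block has norm $|e''|\ge\frac12$.

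\emph{Step 2.} Suppose that $X\notin E_i$. If $z(X)$ violates the bound on $|z|$ in the definition of $E_i$, then $|z(X)-z(Y)|\ge\frac12$, and $N_{zz}$ is indefinite by Lemma~\ref{est}(b). So assume that it satisfies this bound. In that range $\phi_1,\dots,\phi_{i-1}$ are affine in $z$, and therefore $\Delta_zv(X)=0$.

If $Y\in\Omega$, then $i=4$ and $|\omega(X)|>\frac12$. By parts (b) and (e) of Lemma~\ref{est}, $\tr N_{zz}>0$ and $\Theta(Y)<\Theta(X)$. Hence $N$ is indefinite.

Suppose finally that $Y\notin\Omega$ and, for a contradiction, that $N$ is semidefinite. Let $j\le i$ be the smallest index with $X\notin E_j$.

If $j=2$, then $|w(X)|>16$, $D^2_{zw}v(X)=\ep_1DG(w(X))$ and $|D_w^2v(X)|\le C$. By \eqref{G}, \eqref{CS} and Lemma~\ref{est}(c), we get $\ep_1^2/4\le C\ep_2$, which is false.

If $j=3$, then $Y\in S_3$, and Lemma~\ref{est}(a) gives $|\tr N_{zz}|\le C\ep_4\beta$. Also $|N_{w_2w_2}|\le C$ and $|N_{zw_2}|=\ep_1|w(X)|+o(1)$. So \eqref{CS} forces $w(X)=o(1)$. Since $X\notin E_3$, we must have $|\omega_1(X)|>4$. By \eqref{q},
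\[
|N_{zw_1}|\ge\ep_2\ep_3(1-C\ep_4)-o(1),\qquad\text{while}\qquad|N_{w_1w_1}|\le Ck .
\]
Now \eqref{CS} gives $(\ep_2\ep_3)^2\le C\ep_4\ep_2\ep_3$, which is false.

If $j=4$, then $X,Y\in E_3$ and $|\omega(X)-\omega(Y)|\ge\frac14$. By Step 1, the difference of the Hessians of $u_3$ in $(z,\omega)$ has eigenvalues of both signs of size at least $c\beta$. The contribution of $\phi_4$ is $o(\beta)$, so $N$ is indefinite.
\end{proof}

Let $\theta:=\delta^2$ and $B:=\ep_4\beta\theta^3$. Let $T$ be the linear map which sends $(z',w')$ to the point with $\omega=\theta(z_2',z_1')$ and $\zeta=-\theta w'$. On the set $\{|\zeta|\le\frac12,\ |\omega|\le\frac18\}$, which contains $TQ^*$, the function $(\ep_4\beta)^{-1}v$ equals $H(\zeta)-H^*(\omega)$ plus a quadratic polynomial. Hence
\begin{equation}\label{self}
v(Tx)=-BU(x)+\text{a quadratic polynomial},\qquad\cR D^2v(Tx)=D^2U(x)
\end{equation}
whenever $Tx$ lies in that set, where $\cR$ is the affine map
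\[
\cR M:=-B^{-1}T^t\big(M-D^2v(0)\big)T .
\]
The map $T$ permutes the four coordinate axes cyclically, and $T^4=dI$ with $d=\theta^4/(R^2k\sigma)$. Consequently
\begin{equation}\label{gain}
d=k^{-13/6+o(1)},\qquad B=k^{-1+o(1)},\qquad\mu:=B^4/d^2=k^{1/3+o(1)}>1 .
\end{equation}
The linear part of $\cR^4$ is multiplication by $1/\mu$. So $\cR$ has a unique fixed point $M_*$, and $\cR^jM\to M_*$ as $j\to\infty$ for every $M$.

To compare different steps, we trap the Hessians of all earlier steps in a closed set $\cO:=\cO_1\cup\cO_2\subseteq\Sy_4$. Here $N\in\cO_1$ means that
\[
\lmin(N_{zz})\le-100,\qquad\lmax(N_{ww})\ge0,\qquad\max\{\lmax(N_{zz}),\lmax(N_{ww})\}\ge100,
\]
and $N\in\cO_2$ means that
\[
\tr N_{zz}\le0,\quad|N_{zw}|\le\ep_2,\quad\lmin(N_{ww})\le-100,\quad100\le\lmax(N_{ww})\le2|\lmin(N_{ww})| .
\]

\begin{lem}\label{trap}
The set $\cO$ has the following properties.
\begin{enumerate}
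\item[(a)] If $N\in\cO$ and $Y\in Q$, then $N-D^2v(Y)$ is indefinite.
\item[(b)] If $\lmin(M_{zz})\le0\le\lmax(M_{ww})$, then $\cR M\in\cO_1$. In particular, $\cR\cO\subseteq\cO$ and $M_*\in\cO$.
\item[(c)] If $X\in Q\setminus TQ^*$, then $\cR D^2v(X)\in\cO$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $Z:=N-D^2v(Y)$. By Lemma~\ref{est}(d), $Z$ is indefinite if $N\in\cO_1$, and $Z$ has a positive eigenvalue if $N\in\cO_2$. Suppose that $N\in\cO_2$ and $Z\ge0$. Then $\lmin(D_w^2v(Y))\le\lmin(N_{ww})\le-100$. Hence $Y\in S_2$ and $|N_{ww}|\le2|D_w^2v(Y)|$. Also $0\le\tr Z_{zz}\le-\Delta_zv(Y)$, so $Y\notin\Omega$. Lemma~\ref{est}(c) and \eqref{G} now give $|Z_{zw}|\ge\ep_1/2$ and $\tr Z_{zz}\tr Z_{ww}\le C\ep_2$. This contradicts \eqref{CS}.

(b) Let $\hat v$ be $(\ep_4\beta)^{-1}v$ as a function of $(\zeta,\omega)$. Given $M$, let $\hat N$ be the quadratic form $(\ep_4\beta)^{-1}(M-D^2v(0))$ written in these variables, and let $N:=\cR M$. Up to interchanging $\omega_1$ and $\omega_2$,
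\begin{equation}\label{dict}
N_{zz}=-\theta^{-1}\hat N_{\omega\omega},\qquad N_{ww}=-\theta^{-1}\hat N_{\zeta\zeta},\qquad|N_{zw}|=\theta^{-1}|\hat N_{\zeta\omega}| .
\end{equation}
We have $D_\zeta^2\hat v(0)=c_0\delta I$ and $D_\omega^2\hat v(0)\le-AI$. So the hypothesis gives $\lmin(\hat N_{\zeta\zeta})\le-c_0\delta$ and $\lmax(\hat N_{\omega\omega})\ge A$. Since $\delta/\theta\to\infty$, we get $N\in\cO_1$. Every element of $\cO$ satisfies the hypothesis, and $\cO$ is closed, so the remaining claims follow.

(c) We use \eqref{dict} with $M=D^2v(X)$, and distinguish three cases according to the coordinates of $X$.

Suppose that $|z|>2$ or $|\omega|>\frac12$. By parts (e) and (b) of Lemma~\ref{est}, $\tr\hat N_{\omega\omega}\ge c$ and $\lmin(\hat N_{\zeta\zeta})\le-c_0\delta$. Thus $N\in\cO_1$.

Suppose that $|z|\le2\ep_5$ and $\frac18<|\omega|\le\frac12$. By \eqref{u3}, $\hat N_{\omega\omega}$ is within $C\ep_5/\ep_4+o(1)$ of $D^2\psi(\omega)-D^2\psi(0)$. It therefore has eigenvalues of both signs of size at least $c$. Moreover, $\lmin(\hat N_{\zeta\zeta})\le0$. For $|\zeta|\ge\frac12$ this holds because $\hat N_{\zeta\zeta}=D^2H(\zeta)+o(1)$, and for $|\zeta|\le\frac12$ it holds because $\tr\hat N_{\zeta\zeta}=2c_0\delta(\chi(8\omega)-1)$. Again $N\in\cO_1$.

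In the remaining case $|z|\le2$ and $|\omega|\le\frac12$, and either $|z|>2\ep_5$ or $|\omega|\le\frac18$. Then $\tr\hat N_{\omega\omega}\ge0$ by Lemma~\ref{est}(e). The term of $\phi_4$ containing $P$ has no mixed derivatives at $X$, so $\hat N_{\zeta\omega}=O(1/R)=o(\theta)$. The matrix $\hat N_{\zeta\zeta}-D^2H(\zeta)$ is $o(1)$ and vanishes when $|\zeta|\le\frac12$, so its norm is at most $|\zeta|/10$. If $|\zeta|\ge200\theta$, it follows that $N\in\cO_2$. Otherwise $200\theta<|\omega|\le\frac18$, and \eqref{self} gives $N=D^2U(T^{-1}X)\in\cO_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{four}]
Let $K_0:=D^2v(Q\setminus\intr TQ)$. If $X\in TQ^*\setminus\intr TQ$, then by \eqref{self} the matrix $\cR D^2v(X)$ equals $D^2U(T^{-1}X)=D^2v(T^{-1}X)$, and its diagonal blocks are traceless. Together with Lemma~\ref{trap}, this shows that
\begin{equation}\label{incl}
\cR K_0\subseteq D^2v(Q^*)\cup\cO,\qquad\cR^jK_0\subseteq\cO\ \text{ for }j\ge2,\qquad K_0\cap\cO=\emptyset .
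\end{equation}
We check that $K:=\bigcup_{j\in\Z}\cR^jK_0-M_*$ satisfies the hypotheses of Proposition~\ref{oper}. We have $\mu K=K$. Since $M_*\notin K_0$, the set $K$ is a locally finite union of compact subsets of $\Sy_4\setminus\{0\}$.

By Lemma~\ref{within} and compactness, $D^2v$ embeds $Q^*$ in $\Sy_4$, and there is $\kappa>0$ such that all differences of elements of $D^2v(Q^*)$ are $\kappa$-indefinite. By Lemma~\ref{trap}(a) and compactness, the same is true of differences between $K_0$ and any fixed bounded part of $\cO$. The set $\bigcup_{j\ge0}\cR^jK_0$ is bounded, $M_*\in\cO$, and $\cR^4$ is a dilation about $M_*$. So \eqref{incl} gives hypothesis (i), with a smaller $\kappa$.

By \eqref{incl}, $\cR^iK_0$ and $\cR^jK_0$ are disjoint when $|i-j|\ge2$. After applying a power of $\cR$, it suffices to check (ii) at points of $K_0\setminus\cR^{-1}K_0$. A small neighborhood of such a point misses $\cO$ and meets $\cR^jK_0$ only for $j=0,1$. In it, $K+M_*$ lies in the submanifold $D^2v(\intr Q^*)$. This gives (ii).

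Now define
\[
\tilde u:=U+\sum_{j\ge0}(-B)^j\,(v-U)\circ T^{-j}.
\]
The series converges uniformly and is locally finite away from the origin. We have $\tilde u=v$ outside $TQ$. By \eqref{self}, $\tilde u(Tx)+B\tilde u(x)$ is a quadratic polynomial on $Q$, and $\cR D^2\tilde u(Tx)=D^2\tilde u(x)$ for $x\in Q\setminus\{0\}$. It follows that $D^2\tilde u\in\bigcup_{j\ge0}\cR^{-j}K_0$ on $Q\setminus\{0\}$, and that $\tilde u(dx)-B^4\tilde u(x)$ is a quadratic polynomial on $Q$. By \eqref{gain}, $d^2<B^4<d$. We may therefore subtract from $\tilde u$ a quadratic polynomial, whose Hessian is necessarily $M_*$, to obtain a function $u$ with
\[
u(dx)=d^{1+\alpha_k}u(x)\quad\text{for }x\in Q,\qquad\text{where }d^{1+\alpha_k}=B^4 .
\]
By \eqref{gain}, $\alpha_k\to\frac{11}{13}$, and we take $k$ so large that $0<\alpha_k<\alpha$. Then $u\in C^1$ and $Du(0)=0$. Since $Du(dx)=d^{\alpha_k}Du(x)$ and $Du\not\equiv0$, the function $u$ is not $C^{1,\alpha}$ near the origin.

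On $Q\setminus\{0\}$ the Hessian of $u$ lies in $K$ and stays away from $0$. Proposition~\ref{oper} gives an $F$ satisfying (F1) and (F2) such that \eqref{eq} holds classically there. It remains to check the equation at the origin. Suppose that $\varphi\in C^2$ and that $u-\varphi$ has a strict local extremum at $0$. For small $t\ne0$, the function $u-\varphi-tz_1$ has a local extremum of the same type at a point $x_t$, with $x_t\to0$ as $t\to0$. Its gradient at $0$ is nonzero, so $x_t\ne0$. The viscosity inequality for $\varphi$ holds at $x_t$ and passes to the limit. Thus $u$ is a viscosity solution in $B_1$.
\end{proof}

\end{document}
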